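\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbb E}
\newcommand{\J}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\htt}{\mathcal H}
\newcommand{\vare}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\umd}{UMD}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Martingale transforms in non-reflexive spaces]
{On martingale transforms in non-reflexive Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how slowly the UMD-constants of the $n$-dimensional subspaces of a
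non-superreflexive Banach space can grow. The answer is
$\sqrt{\log n\,\log\log n}$: this order is reached in every such space, and there
is a non-reflexive space in which it is not exceeded. All $n$-dimensional
subspaces of the latter space are within distance $C\log n$ of Euclidean space,
so that Kadets' criterion for superreflexivity is sharp. As a corollary we find
the critical growth for smooth homogeneous Fourier multipliers. It is $\log n$
for the odd ones and $\sqrt{\log n\,\log\log n}$ for the even ones.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}\label{se:intro}

For a Banach space $X$ and $p\in(1,\infty)$, the constant $\umd_p(X)$ is the
least $c\in[0,\infty]$ such that
\[
 \Big\|\sum_k\alpha_kd_k\Big\|_{L^p_X}\le c\,\Big\|\sum_kd_k\Big\|_{L^p_X}
\]
for all finite $X$-valued martingale difference sequences $(d_k)$ and all signs
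$\alpha_k$. By theorems of Burkholder \cite{Burk2} and Bourgain \cite{Bou}, it is
finite exactly when the Hilbert transform $\htt$ is bounded on $L^p_X(\R)$.
In this case $X$ is superreflexive \cite{Maurey,Aldous}. Hence, if $X$ is not
superreflexive, the three sequences
\[
 u_n(X):=\sup_E\umd_2(E),\quad
 h_n(X):=\sup_E\|\htt\|_{L^2_E\to L^2_E},\quad
 d_n(X):=\sup_E d(E,\ell^2_{\dim E})
\]
tend to infinity. Here $E$ runs through the subspaces of $X$ of dimension at most
$n$, and $d$ is the Banach--Mazur distance. Clearly $u_n\le d_n$ and
$h_n\le d_n$. We ask how slow the growth can be.

The known lower bounds come from the summation operators
\[
 \sigma_N:\ell^1_N\to\ell^\infty_N,\qquad
 \sigma_N(a):=\Big(\sum_{i\le j}a_i\Big)_{j=1}^N ,
\]
which by a theorem of James \cite{James} factor uniformly through every
non-superreflexive space. Kadets \cite{Kadets} proved in 1978 that a space with
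$d_n(X)=o(\log n)$ is superreflexive. The same holds with $h_n$ in place of
$d_n$, because
\begin{equation}\label{eq:defant}
 \|\htt\otimes\sigma_N:L^2_{\ell^1_N}(\R)\to L^2_{\ell^\infty_N}(\R)\|
 \sim\log(N+1),
\end{equation}
see \cite{Defant,PW}. Non-reflexive spaces can be rather close to Hilbert space,
as the examples of James \cite{James2} and of Pisier and Xu \cite{PX} show (see
also \cite{Pisier}). To our knowledge it has remained open whether the logarithm
in Kadets' theorem is attained by a non-reflexive space.

For martingale transforms the question was raised by Geiss, Montgomery-Smith and
Saksman \cite[Section 5]{GMS}. They proved that the norms of even homogeneous
multipliers are linearly equivalent to the UMD-constant, and those of odd ones to
the norm of $\htt$. They pointed out that $\umd_2(\sigma_N)\sim\log N$ would give
$u_n(X)\ge c\log n$ for all non-superreflexive $X$, and they asked for the
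quantitative relation between UMD-constants of subspaces and superreflexivity.
The lower bound $\umd_2(\sigma_N)\ge c\sqrt{\log N}$ was known from
\cite{Geiss}; see also \cite{Wenzel}. Recently Lorist and van Neerven \cite{LvN}
showed that this is the true order, and so disproved the linear equivalence of the
UMD-constant and the norm of $\htt$. For non-superreflexive spaces this leaves the
bound $u_n(X)\ge c\sqrt{\log n}$, and no example near it. It turns out that
neither $\log n$ nor $\sqrt{\log n}$ is the right answer.

\begin{theorem}\label{th:main}
\begin{enumerate}[{\rm (i)}]
\item If $X$ is not superreflexive, then there is a $c(X)>0$ such that
\[
 u_n(X)\ge c(X)\sqrt{\log n\,\log\log n}\qquad(n\ge3).
\]
\item There is a non-reflexive Banach space $\J$ such that
\[
 u_n(\J)\le C\sqrt{\log n\,\log\log n}\qquad(n\ge3).
\]
\end{enumerate}
\end{theorem}

The same space settles the question about Euclidean distances.

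\begin{theorem}\label{th:kadets}
The non-reflexive space $\J$ satisfies $d_n(\J)\le C\log n$ for $n\ge2$.
\end{theorem}

Let $m$ be a multiplier on $\R^d$, $d\ge2$, which is smooth off the origin and
homogeneous of order zero. Let $t_n(X)$ be the supremum of the norms of the
associated operator $T_m$ on $L^p_E(\R^d)$, taken over the same subspaces $E$ as
above.

\begin{corollary}\label{cor:mult}
Let $p\in(1,\infty)$. Put $\varphi(n):=\sqrt{\log n\,\log\log n}$ if $m$ is real,
even and not constant, and $\varphi(n):=\log n$ if $m$ is purely imaginary, odd
and not zero. Then every Banach space with $\liminf_n t_n(X)/\varphi(n)=0$ is
superreflexive, whereas $t_n(\J)\sim\varphi(n)$.
\end{corollary}

The first case covers the real and the imaginary part of the Beurling--Ahlfors
transform, and the second one covers the Riesz transforms.

The space $\J$ is not new. It is the version for continuous functions of the
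interpolation space $(v_1,\ell_\infty)_{1/2,2}$ of Pisier and Xu \cite{PX}. We
define it directly by counting oscillations; for the relation between such counts
and real interpolation see \cite{PX,MSZ}. The new step is to attach to every
$n$-dimensional subspace a tree of intervals, on which each function of the
subspace splits into constant pieces that live for $O(\log n)$ generations. We
then take the Euclidean norm of the increments over the tree, as is done for the
dyadic tree in \cite{LvN}, and obtain Theorem \ref{th:kadets}. For Theorem
\ref{th:main}(ii) the generations are grouped into dyadic blocks, in the manner of
the Rademacher--Menshov argument, and the estimate of Lorist and van Neerven is
applied on each block. That estimate is the only recent result we use.

The iterated logarithm has a simple origin. A martingale transform turns a random
point mass on $2^M$ points into a measure whose distribution function performs a
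random walk of $M$ steps. Two such walks can be coupled so that they enclose an
area of order $M\log M$.

Section \ref{se:definitions} fixes the notation and introduces $\J$. Our main
result, Theorem \ref{th:upper}, contains the two upper estimates and is proved in
Section \ref{se:results}. Section \ref{se:lower} treats arbitrary
non-superreflexive spaces and completes the proofs of the statements above.
Section \ref{se:remarks} contains some comments.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Definitions and preliminary results}\label{se:definitions}

All Banach spaces are real. The letters $c,C$ denote positive absolute constants
which may change from line to line.

\medskip
\paragraph{\bf Martingale transforms.}
Let $\Omega=\{-1,1\}^M$ carry the uniform probability, and let $\E_k$ be the
conditional expectation given the first $k$ coordinates. For
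$\alpha\in\{-1,1\}^M$ put
\[
 T_\alpha:=\sum_{k=1}^M\alpha_k(\E_k-\E_{k-1}).
\]
This is a self-adjoint contraction of $L^2(\Omega)$, and we use the same symbol
for its action on vector-valued functions. For an operator $S:X\to Y$, let
$\umd_p(S)$ be the least constant such that
$\|ST_\alpha f\|_{L^p_Y}\le\umd_p(S)\|f\|_{L^p_X}$ for all $M$, all $\alpha$ and
all $f:\Omega\to X$ of mean zero. For arbitrary $f$ the inequality holds with
twice this constant. For $S=Id_X$ one recovers $\umd_p(X)$, see \cite{Maurey}.

We need two facts. The first is the classical extrapolation inequality
\begin{equation}\label{eq:extra}
 \umd_p(S)\le C(p,r)\,\umd_r(S)\qquad(1<p,r<\infty),
\end{equation}
whose proof is the same for operators as for spaces; see \cite{Burk1,Geiss2,PW}.
The second is the theorem of Lorist and van Neerven \cite[Section 3]{LvN}:
\begin{equation}\label{eq:LvN}
 \umd_2(\sigma_N)\le C\sqrt{\log(N+1)} .
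\end{equation}

\begin{lemma}\label{le:sum}
Let $r\in\{3/2,3\}$ and $q\ge1$. For finitely many functions
$f_i:\Omega\to\R^{N_i}$ with $N_i\le8^q$ one has
\[
 \Big\|\Big(\sum_i\|\sigma_{N_i}T_\alpha f_i\|_\infty^r\Big)^{1/r}\Big\|_{L^2}
 \le C\sqrt q\,\Big\|\Big(\sum_i\|f_i\|_1^r\Big)^{1/r}\Big\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $S$ be the $\ell^r$-direct sum of the $\sigma_{N_i}$. Fubini's theorem gives
$\umd_r(S)\le\max_i\umd_r(\sigma_{N_i})$. Now apply \eqref{eq:extra} on both sides
and use \eqref{eq:LvN}.
\end{proof}

\paragraph{\bf The space $\J$.}
For $F:[0,1]\to\R$ and an interval $I$ with endpoints $a<b$ we write
$\Delta_IF:=F(b)-F(a)$. Let $F$ be continuous and $\lambda>0$. The truncated
variation of $F$ is
\[
 V(F,\lambda):=\sup\sum_I\big(|\Delta_IF|-\lambda\big)_+ ,
\]
where the supremum is over finite families of non-overlapping intervals. Let
$N(F,\lambda)$ be the largest number of non-overlapping intervals with
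$|\Delta_IF|>\lambda$. We put
\[
 \|F\|^2:=2\int_0^\infty V(F,\lambda)\,d\lambda,\qquad
 N_j(F):=N(F,2^{-j}),\qquad
 \Phi(F):=\sum_{j\in\Z}4^{-j}N_j(F).
\]
The space $\J$ consists of all continuous $F$ with $F(0)=0$ and $\|F\|<\infty$.

\begin{lemma}\label{le:J}
\begin{enumerate}[{\rm (i)}]
\item $\J$ is a non-reflexive Banach space, and $|\Delta_IF|\le\|F\|$ for all $I$.
\item $\Phi(F)/6\le\|F\|^2\le3\,\Phi(F)$.
\item For each $j$ there are at most $N_j(F)$ points of $(0,1)$ which cut $[0,1]$
into closed intervals on each of which $F$ has oscillation at most $2^{1-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $V(F,\lambda)$ is even and convex in $F$, and
$V(tF,t\lambda)=tV(F,\lambda)$ for $t>0$. So $\|F\|^2$ is even, convex and
homogeneous of degree two. Testing with one interval gives
$|\Delta_IF|\le\|F\|$. Thus we have a norm which dominates the supremum norm.
Since $V(\cdot,\lambda)$ is lower semicontinuous under pointwise convergence,
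Fatou's lemma gives completeness. The functions $t\mapsto t^k$ satisfy
$V=(1-\lambda)_+$ and so have norm one. They have no weak cluster point, because
point evaluations are bounded and the pointwise limit is discontinuous.

(ii) We have
$\lambda N(F,2\lambda)\le V(F,\lambda)\le\int_\lambda^\infty N(F,t)\,dt$.
Hence $\|F\|^2$ lies between $A/2$ and $2A$, where $A:=\int_0^\infty tN(F,t)\,dt$.
By monotonicity of $N(F,\cdot)$ we have $\frac38\Phi(F)\le A\le\frac32\Phi(F)$.

(iii) Move from $0$ to the right, and cut whenever the oscillation since the last
cut reaches $2^{1-j}$. Each completed interval contains a subinterval $I$ with
$|\Delta_IF|>2^{-j}$.
\end{proof}

\paragraph{\bf Superreflexivity.}
A space $X$ is superreflexive if every space finitely representable in $X$ is
reflexive. We use James' theorem in the following well-known form.

\begin{lemma}\label{le:james}
If $X$ is not superreflexive, then there is a $C_0$ with the following property.
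For every $N$ there are $x_1,\dots,x_N\in X$ with $\|x_i\|\le1$ such that, for all
$a\in\R^N$ and $k\le N$,
\begin{equation}\label{eq:james}
 \max\Big\{\Big|\sum_{i\le k}a_i\Big|,\ \Big\|\sum_{i\le k}a_ix_i\Big\|\Big\}
 \le C_0\Big\|\sum_{i\le N}a_ix_i\Big\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be non-reflexive and finitely representable in $X$. Its unit ball contains
a sequence without weakly convergent subsequences. By
\cite[Theorem 1.5.6]{AK} this sequence has a basic subsequence $(y_i)$, which is
not weakly null. After passing to a further subsequence and rescaling, we have
$\|y_i\|\le1$ and $y^*(y_i)=\delta>0$ for some $y^*\in Y^*$ and all $i$. Then
$(y_i)_{i\le N}$ satisfies \eqref{eq:james} with a constant independent of $N$.
Finite representability carries these vectors into $X$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

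\section{The main result}\label{se:results}

\begin{theorem}\label{th:upper}
Every subspace $E\subseteq\J$ of dimension $n\ge3$ satisfies
\[
 d(E,\ell^2_n)\le C\log n\qquad\text{and}\qquad
 \umd_2(E)\le C\sqrt{\log n\,\log\log n}.
\]
\end{theorem}

The proof is given at the end of the section. We first build a tree adapted to $E$
and describe the norm of $E$ on this tree (Proposition \ref{pr:structure}). Then
we estimate martingale transforms on trees (Proposition \ref{pr:transform}).

Throughout the section $E$ is fixed, and
\[
 \nu:=\lceil\log_2n\rceil,\qquad L:=2\nu+10 .
\]
Let $A_1,\dots,A_n$ be an Auerbach basis of $E$. So $\|A_i\|=1$, and the
coefficients of any $F\in E$ are bounded by $\|F\|$. If $\|F\|=1$ and
$|\Delta_IF|>2^{-j}$, then $|\Delta_IA_i|>2^{-j-\nu}$ for some $i$. Hence
$N_j(F)\le\sum_iN_{j+\nu}(A_i)$. As $\Phi(A_i)<\infty$, we may fix a power of two
$K\ge L$ such that
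\begin{equation}\label{eq:tail}
 \sum_{j>K-L}4^{-j}N_j(F)\le\frac1{20}\qquad(F\in E,\ \|F\|=1).
\end{equation}
No constant below depends on $K$.

\begin{lemma}\label{le:tree}
There are finite sets
$\emptyset=\Pi_0\subseteq\Pi_1\subseteq\dots\subseteq\Pi_K\subseteq(0,1)$ such
that the partitions $\cP_k$ of $(0,1]$ into intervals $(a,b]$ with cut points
$\Pi_k$ have the following properties.
\begin{enumerate}[{\rm (a)}]
\item Each interval of $\cP_k$, $k<K$, is a union of at most $8$ intervals of
$\cP_{k+1}$.
\item Each $F\in E$ has oscillation at most $2^{L-k-2}\|F\|$ on the closure of each
$I\in\cP_k$.
\item $\sum_{k=0}^K4^{-k}\#\Pi_k\le2^{-10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_{i,k}$ be the set given by Lemma \ref{le:J}(iii) for $A_i$ and
$j=k+\nu+3-L$. Let $Y_k$ be the union of the $Z_{i,l}$ with $i\le n$ and
$0\le l\le k$. Any set $\Pi_k\supseteq Y_k$ satisfies (b), since
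$n\,2^{1-j}\le2^{L-k-2}$. As $\Phi(A_i)\le6$, we have
\[
 \sum_{k\ge0}4^{-k}\#Y_k\le\frac43\sum_{i}\sum_{k\ge0}4^{-k}\#Z_{i,k}
 \le 8n\,4^{\nu+3-L}\le2^{-11}.
\]
Put $\Pi_K:=Y_K$. For $k=K-1,\dots,0$, let $\Pi_k$ consist of $Y_k$ and of every
eighth point of $\Pi_{k+1}$, counted from the left. These sets are nested and
satisfy (a). Moreover $\#\Pi_k\le\#Y_k+\#\Pi_{k+1}/8$, so that
\[
 \sum_k4^{-k}\#\Pi_k\le2^{-11}+\frac12\sum_k4^{-k}\#\Pi_k .
\]
This proves (c), and (c) forces $\Pi_0=\emptyset$.
\end{proof}

We regard the intervals $I\in\cP_k$, $1\le k\le K$, as the \emph{nodes} of level
$k$ of a tree. An interval which occurs on several levels gives several nodes.
Two nodes of level $k$ are \emph{siblings} if they lie in the same interval of
$\cP_{k-1}$. An \emph{array} is a real function $h=(h_I)$ on the nodes, and
$\|h\|_2$ is its Euclidean norm. A function $F$ defines the array
$\widehat F_I:=\Delta_IF$, and a measure $\mu$ defines the array
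$\widehat\mu_I:=\mu(I)$. For arrays $h,g$ put
\[
 \Lambda(h,g):=\sum_{I<I'}h_Ig_{I'},
\]
where the sum is over all pairs of siblings with $I$ to the left of $I'$. By (a),
\begin{equation}\label{eq:Lambda}
 |\Lambda(h,g)|\le8\,\|h\|_2\|g\|_2 .
\end{equation}

A \emph{chain} is a set of nodes $I_{a+1}\supseteq\dots\supseteq I_b$ with $I_k$
of level $k$. Its length is $b-a$. Two chains are disjoint if they have no node in
common. A \emph{representation} of an array $h$ is a finite sum
\begin{equation}\label{eq:rep}
 h=\sum_{j\in\Z}\ \sum_{\gamma\in\cC_j}\theta_{j,\gamma}\one_\gamma,
 \qquad|\theta_{j,\gamma}|\le2^{-j},
\end{equation}
in which each $\cC_j$ is a family of pairwise disjoint chains of length at most
$L$. Its \emph{cost} is $(\sum_j4^{-j}\#\cC_j)^{1/2}$, and $[h]$ denotes the
infimum of the costs. Single nodes are chains, so $[h]<\infty$. A shift of the
index $j$ shows that $[th]\le2|t|[h]$. We shall often use that, for a finite set
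$J\subseteq\Z$,
\begin{equation}\label{eq:geom}
 \Big(\sum_{j\in J}2^{-j}\Big)^2\le4\sum_{j\in J}4^{-j}.
\end{equation}

\begin{lemma}\label{le:chains}
\begin{enumerate}[{\rm (i)}]
\item $\|h\|_2\le2\sqrt L\,[h]$ for every array $h$.
\item Let $\mu$ be a linear combination of at most $s$ point masses with
$|\mu(I)|\le\theta$ for all nodes $I$. Then the restriction of $\widehat\mu$ to at
most $L$ consecutive levels is a combination, with coefficients bounded by
$\theta$, of the indicators of at most $2s$ disjoint chains of length at most $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In \eqref{eq:rep} a node lies on at most one chain of each $\cC_j$. By
\eqref{eq:geom}, $h_I^2\le4\sum_j4^{-j}\sum_{\gamma\in\cC_j}\one_\gamma(I)$. Now
sum over $I$.

(ii) Group the nodes of the given levels according to the set of atoms of $\mu$
which they contain. The nodes belonging to one non-empty set form a chain, and
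$\widehat\mu$ is constant on it. Any two of the sets which occur are nested or
disjoint, so there are at most $2s$ of them.
\end{proof}

\begin{proposition}\label{pr:structure}
Let $F\in E$.
\begin{enumerate}[{\rm (i)}]
\item There are arrays $h,r$ with $\widehat F=h+r$ and $[h]+\|r\|_2\le C\|F\|$.
\item There is an array $g$ with $[g]\le C\|F\|$ and
$\Lambda(\widehat F,g)\ge\|F\|^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $\|F\|=1$, and we write $N_j:=N_j(F)$. Then $N_j=0$ for $j\le0$, and
$1/3\le\sum_j4^{-j}N_j\le6$.

(i) By Lemma \ref{le:J}(iii) there are right-continuous step functions $F_j$ with
at most $N_j$ jumps and $\|F-F_j\|_\infty\le2^{1-j}$. For $j\le0$ we take $F_j=0$.
The difference $F_j-F_{j-1}$ has at most $2N_j$ jumps, and its increments are
bounded by $12\cdot2^{-j}$. Let $h^j$ be the array of these increments, restricted
to the levels $j<k\le j+L$, and let $h:=\sum_{j\ge1}h^j$. Lemma
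\ref{le:chains}(ii) gives
\[
 [h]^2\le C\sum_j4^{-j}N_j\le C .
\]
For a node $I$ of level $k$ we have $h_I=\Delta_I(F_{k-1}-F_{k-L-1})$. So
$r:=\widehat F-h$ is given by
\[
 r_I=\Delta_I(F-F_{k-1})+\Delta_IF_{k-L-1}.
\]
The first term has modulus at most $2^{3-k}$. The second term vanishes for all but
$N_{k-L-1}$ nodes of level $k$, and by Lemma \ref{le:tree}(b) its modulus is at
most
\[
 |\Delta_IF|+2\|F-F_{k-L-1}\|_\infty\le9\cdot2^{L-k}.
\]
With Lemma \ref{le:tree}(c) we conclude that
\[
 \|r\|_2^2\le C\sum_{k=1}^K4^{-k}(\#\Pi_k+1)+C\sum_{k=1}^K4^{L-k}N_{k-L-1}\le C .
\]

(ii) For $y\in(0,1]$ let $y_k$ be the left endpoint of the interval of $\cP_k$
which contains $y$. If $\gamma$ is the chain of the nodes containing $y$ on the
levels $j<k\le j+L$, then
\begin{equation}\label{eq:telescope}
 \Lambda(\widehat F,\one_\gamma)
 =\sum_{k=j+1}^{j+L}\big(F(y_k)-F(y_{k-1})\big)=F(y_{j+L})-F(y_j).
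\end{equation}
Fix $1\le j\le K-L$. Choose $N_j$ non-overlapping intervals $[a,b]$ with
$|F(b)-F(a)|>2^{-j}$. By continuity we may assume $a>0$. Discard those for which
$[a,b)$ meets $\Pi_j$; there are at most $\#\Pi_j$ of them. Each remaining interval
satisfies $a_j=b_j$. Writing $s_{a,b}:=\sgn(F(b)-F(a))$, we get from Lemma
\ref{le:tree}(b) that
\begin{equation}\label{eq:osc}
 s_{a,b}\big(F(b_{j+L})-F(a_{j+L})\big)\ge2^{-j}-2\cdot2^{-j-2}=2^{-j-1}.
\end{equation}
Put $\mu_j:=2^{-j}\sum s_{a,b}(\delta_b-\delta_a)$, summed over the remaining
intervals. Let $g^j$ be the restriction of $\widehat\mu_j$ to the levels
$j<k\le j+L$, and let $g:=\sum_{j=1}^{K-L}g^j$. By \eqref{eq:telescope},
\eqref{eq:osc}, \eqref{eq:tail} and Lemma \ref{le:tree}(c),
\[
 \Lambda(\widehat F,g)\ge\frac12\sum_{j=1}^{K-L}4^{-j}(N_j-\#\Pi_j)
 \ge\frac12\Big(\frac13-\frac1{20}-2^{-10}\Big)\ge\frac18 .
\]
The measure $\mu_j$ has at most $2N_j$ atoms. Since the intervals do not overlap,
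its distribution function is bounded by $2^{-j}$, and so $|\mu_j(I)|\le2^{1-j}$
for all nodes. Lemma \ref{le:chains}(ii) gives $[g]\le C$. The array $8g$ is as
required.
\end{proof}

We now group the levels. Let $q\le K$ be a power of two. A \emph{block} of length
$q$ is a set of levels $\{s+1,\dots,s+q\}\subseteq\{1,\dots,K\}$ with $q$ dividing
$s$. Given such a block and an interval $I\in\cP_s$, the nodes contained in $I$
whose levels belong to the block form a \emph{cell} of length $q$. Its nodes of
level $s+q$ are its \emph{bottom nodes}; there are at most $8^q$ of them. The cells
of length $q$ partition the set of nodes, and these partitions become coarser as
$q$ grows. Siblings always lie in the same cell. Hence, for each $q$,
\begin{equation}\label{eq:split}
 \Lambda(h,g)=\sum_{D\text{ of length }q}\Lambda(h\one_D,g\one_D).
\end{equation}

A chain \emph{crosses} a cell $D$ if it is contained in $D$ and has the same length
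as $D$. A cell has at most $8$ nodes on its first level, so at most $8$ pairwise
disjoint chains cross it. The set of levels of any chain is the disjoint union of
the maximal blocks contained in it, and at most two of these have a given length.
This cuts the chain into \emph{pieces}. Each piece crosses a cell, and there are at
most two pieces of each length.

Let $\cA_D$ be the space of arrays $u$ which are supported in $D$ and additive
there: the value at each node of $D$ is the sum of the values at the bottom nodes
below it. For $u\in\cA_D$ let $u^\circ$ be the vector of its values at the bottom
nodes, ordered from left to right. With $\sigma$ the summation operator of the
appropriate size, we put
\[
 \|u\|_D:=\|u^\circ\|_1,\qquad \rho_D(u):=\|\sigma u^\circ\|_\infty .
\]
If $\gamma$ crosses $D$, then $\one_\gamma\in\cA_D$ and $\|\one_\gamma\|_D=1$.
Moreover, $\Lambda(u,\one_\gamma)$ is the sum of $u$ over the bottom nodes to the
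left of the last node of $\gamma$, and $\Lambda(\one_\gamma,u)$ is the sum over
those to the right. Therefore
\begin{equation}\label{eq:cross}
 |\Lambda(u,\one_\gamma)|+|\Lambda(\one_\gamma,u)|\le3\rho_D(u).
\end{equation}

For the rest of the section $T=T_\alpha$ is a fixed martingale transform on
$\Omega$.

\begin{lemma}\label{le:cell}
Let $D$ be a cell of length $q$ and let $u:\Omega\to\cA_D$. Let $g$ be an
array-valued function on $\Omega$ such that each $g(\vare)$ has a representation of
cost $\kappa(\vare)$ by chains contained in $D$. Then
\[
 \E|\Lambda(Tu,g)|+\E|\Lambda(g,Tu)|
 \le C\sqrt{q\log(2q)}\;\big(\E\|u\|_D^2\big)^{1/2}\big(\E\kappa^2\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $v:=Tu$ and $U:=(\E\|u\|_D^2)^{1/2}$. For $0\le i\le\log_2q$ let
$\mathcal B_i$ be the set of cells $B\subseteq D$ of length $2^{-i}q$. For such a
cell we have $u\one_B\in\cA_B$ and $\|u\one_B\|_B\le\|u\|_D$. These cells belong
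to $2^i$ blocks, so $\sum_{B\in\mathcal B_i}\|u\one_B\|_B\le2^i\|u\|_D$. Hence the
$\ell^r$-norm of $(\|u\one_B\|_B)_{B\in\mathcal B_i}$ is at most $2^{i/r}\|u\|_D$.
For $r\in\{3/2,3\}$ put
\[
 W_{i,r}:=\Big(\sum_{B\in\mathcal B_i}\rho_B(v\one_B)^r\Big)^{1/r},\qquad
 \xi_i:=\frac1{\sqrt q}\sum_{r\in\{3/2,3\}}2^{i(1/2-1/r)}W_{i,r}.
\]
Lemma \ref{le:sum} gives $\|W_{i,r}\|_{L^2}\le C\sqrt{2^{-i}q}\;2^{i/r}U$. Thus
$\|\xi_i\|_{L^2}\le CU$, and
\begin{equation}\label{eq:xi}
 \E\sum_i\xi_i^2\le C\log(2q)\,U^2 .
\end{equation}

The remaining estimates hold at each point of $\Omega$. Let
$\mathcal B\subseteq\mathcal B_i$ consist of at most $t$ cells. H\"older's
inequality gives
\[
 \sum_{B\in\mathcal B}\rho_B(v\one_B)\le t^{1-1/r}W_{i,r}
 \le\sqrt{qt}\,(2^i/t)^{1/r-1/2}\,\xi_i .
\]
Since $1/r-1/2=\pm1/6$, the better choice of $r$ yields
\begin{equation}\label{eq:holder}
 \sum_{B\in\mathcal B}\rho_B(v\one_B)
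 \le\sqrt{qt}\,\min\{2^i/t,\ t/2^i\}^{1/6}\,\xi_i .
\end{equation}

Let $(\cC_j)$ be the families in the representation of $g$. For $b\ge0$ let $J_b$
be the set of all $j$ with $2^b\le\#\cC_j<2^{b+1}$, and let $j\in J_b$. The pieces
of length $2^{-i}q$ of the chains in $\cC_j$ cross at most $2^{b+2}$ cells of
$\mathcal B_i$, each of them at most $8$ times. By \eqref{eq:cross} and
\eqref{eq:holder},
\[
 \sum_{\gamma\in\cC_j}\big(|\Lambda(v,\one_\gamma)|+|\Lambda(\one_\gamma,v)|\big)
 \le C\sqrt q\;2^{b/2}\sum_i2^{-|i-b|/6}\xi_i .
\]
Put $w_b:=2^{b/2}\sum_{j\in J_b}2^{-j}$. By \eqref{eq:geom} we have
$\sum_bw_b^2\le4\kappa^2$. Multiplying the last display by $2^{-j}$ and summing
over $j$, we obtain from Young's inequality that
\[
 |\Lambda(v,g)|+|\Lambda(g,v)|
 \le C\sqrt q\sum_{i,b}2^{-|i-b|/6}\xi_iw_b
 \le C\sqrt q\,\Big(\sum_i\xi_i^2\Big)^{1/2}\kappa .
\]
Take expectations and use \eqref{eq:xi}.
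\end{proof}

\begin{proposition}\label{pr:transform}
For all array-valued functions $h,g$ on $\Omega$ one has
\[
 |\E\Lambda(Th,g)|\le C\sqrt{L\log L}\;
 \big(\E[h]^2\big)^{1/2}\big(\E[g]^2\big)^{1/2}.
\]
\end{proposition}

\begin{proof}
At each point of $\Omega$ choose representations of $h$ and $g$ of cost at most
$2[h]$ and $2[g]$. Cut all chains into their pieces, and collect the pieces of
equal length. This gives
\[
 h=\sum_qh^{(q)},\qquad g=\sum_qg^{(q)},
\]
where $q$ runs through the powers of two not exceeding $L$. We write
$h^{(\le q)}$ and $h^{(<q)}$ for the corresponding partial sums, and likewise for
$g$. We record two estimates for $h$, which hold equally for $g$. In both of them
$D$ runs through the cells of length $q$, and $(\cC_j)$ are the families of chains
representing $h$.

First, $h^{(q)}\one_D\in\cA_D$. Let $J(D)$ be the set of all $j$ such that a piece
of some chain in $\cC_j$ crosses $D$. Then
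$\|h^{(q)}\one_D\|_D\le8\sum_{j\in J(D)}2^{-j}$. Each $j$ belongs to $J(D)$ for at
most $2\#\cC_j$ cells $D$. So \eqref{eq:geom} gives
\begin{equation}\label{eq:long}
 \sum_D\|h^{(q)}\one_D\|_D^2\le C[h]^2 .
\end{equation}

Secondly, let $\gamma\in\cC_j$ and assume that $\gamma\cap D$ is not empty. Then
$\gamma\cap D$ is a chain, and there are three possibilities. It may be shorter
than $q$, which happens for at most two cells; it is then a union of pieces of
length less than $q$. It may be a piece of length $q$, which also happens for at
most two cells. Otherwise it is part of a longer piece. Consequently
$h^{(\le q)}\one_D$ and $h^{(<q)}\one_D$ have representations by chains contained
in $D$, with costs at most $\kappa_D$, where
\begin{equation}\label{eq:short}
 \sum_D\kappa_D^2\le4\sum_j4^{-j}\#\cC_j\le C[h]^2 .
\end{equation}

By the self-adjointness of $T$,
\[
 \E\Lambda(Th,g)=\sum_q\E\Lambda\big(Th^{(q)},g^{(\le q)}\big)
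 +\sum_q\E\Lambda\big(h^{(<q)},Tg^{(q)}\big).
\]
Split each term with index $q$ over the cells of length $q$ as in
\eqref{eq:split}. Since $T$ acts on $\Omega$ only, it commutes with the restriction
to a cell. We apply Lemma \ref{le:cell} in each cell, and then the Cauchy--Schwarz
inequality together with \eqref{eq:long} and \eqref{eq:short}. This bounds the two
terms with index $q$ by
\[
 C\sqrt{q\log(2q)}\;\big(\E[h]^2\big)^{1/2}\big(\E[g]^2\big)^{1/2}.
\]
The sum of $\sqrt{q\log(2q)}$ over the powers of two $q\le L$ is at most
$C\sqrt{L\log L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper}]
Let $F\in E$. Proposition \ref{pr:structure}(i) and Lemma \ref{le:chains}(i) give
$\|\widehat F\|_2\le C\sqrt L\,\|F\|$. For the array $g$ of Proposition
\ref{pr:structure}(ii) we have, by \eqref{eq:Lambda} and Lemma \ref{le:chains}(i),
\[
 \|F\|^2\le8\|\widehat F\|_2\|g\|_2\le C\sqrt L\,\|\widehat F\|_2\|F\| .
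\]
Hence
\[
 cL^{-1/2}\|F\|\le\|\widehat F\|_2\le CL^{1/2}\|F\| .
\]
The map $F\mapsto\widehat F$ is linear, so $d(E,\ell^2_n)\le CL$.

Now let $f:\Omega\to E$. Then $Tf$ also takes its values in $E$, and
$\widehat{Tf}=T\widehat f$. At each point of $\Omega$ we apply Proposition
\ref{pr:structure}(i) to $f$ and Proposition \ref{pr:structure}(ii) to $Tf$. This
gives array-valued functions $h,r,g$ with
\[
 \widehat f=h+r,\qquad[h]+\|r\|_2\le C\|f\|,\qquad[g]\le C\|Tf\|,
\]
and
\[
 \E\|Tf\|^2\le\E\Lambda(Th,g)+\E\Lambda(Tr,g).
\]
By Proposition \ref{pr:transform} the first term on the right is at most
$C\sqrt{L\log L}\,\|f\|_{L^2_E}\|Tf\|_{L^2_E}$. Since $T$ is a contraction on
Hilbert space valued $L^2$, \eqref{eq:Lambda} and Lemma \ref{le:chains}(i) bound
the second term by $C\sqrt L\,\|f\|_{L^2_E}\|Tf\|_{L^2_E}$. Thus
$\umd_2(E)\le C\sqrt{L\log L}$. It remains to recall that
$L=2\lceil\log_2n\rceil+10$.
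\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Non-superreflexive spaces}\label{se:lower}

We turn to the lower estimate. It uses one martingale in $E$ and one in $E^*$,
transformed by two correlated sequences of random signs.

\begin{theorem}\label{th:lower}
Let $N=2^M$, and let $E$ be spanned by vectors $x_1,\dots,x_N$ of norm at most one
which satisfy \eqref{eq:james}. Then
\[
 4C_0^2\,\umd_2(E)^2\ge\frac{M\log M}{8\pi^2}-3M .
\]
\end{theorem}

We begin with the signs.

\begin{lemma}\label{le:coupling}
There are random vectors $\eta,\eta'$, each uniformly distributed on
$\{-1,1\}^M$, such that
\[
 \sum_{1\le u<t\le M}\E\,\eta_t\eta'_u\ge\frac2{\pi^2}\,(M\log M-M).
\]
\end{lemma}

\begin{proof}
Let $H_{tu}:=1/(\pi(t-u))$ for $t\ne u$ and $H_{tt}:=0$. By Hilbert's inequality
this matrix is a contraction of $\ell^2_M$. Hence there is a centered Gaussian
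vector $(\zeta,\zeta')$ in which $\zeta$ and $\zeta'$ are both standard and
$\E\zeta_t\zeta'_u=H_{tu}$. Put $\eta_t:=\sgn\zeta_t$ and
$\eta'_t:=\sgn\zeta'_t$. For $u<t$ the arcsine formula for Gaussian signs gives
\[
 \E\,\eta_t\eta'_u=\frac2\pi\arcsin H_{tu}\ge\frac2{\pi^2(t-u)} .
\]
Finally, $\sum_{u<t}(t-u)^{-1}=\sum_{k=1}^{M-1}(M-k)/k\ge M\log M-M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
We index the vectors by $\Omega=\{-1,1\}^M$ in its lexicographic order. By
\eqref{eq:james} they form a basis of $E$. The functionals $x^*_\tau$ defined by
$\langle x_\omega,x^*_\tau\rangle:=\one_{\{\omega\le\tau\}}$ have norm at most
$C_0$, and so have the basis projections $P_\vare$ onto the span of
$\{x_\omega:\omega<\vare\}$. Put $f(\vare):=x_\vare$ and $g(\vare):=x^*_\vare$.

Fix $\vare$ and $\alpha$. There are numbers $k(\omega)$, of sum zero, such that
\[
 T_\alpha f(\vare)=\sum_\omega k(\omega)x_\omega,\qquad
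 T_\alpha g(\vare)=\sum_\omega k(\omega)x^*_\omega .
\]
To compute them, let $J_t$ be the set of all $\omega$ which first differ from
$\vare$ in the coordinate $t$. The conditional expectation $\E_s$ at $\vare$ is the
average with respect to a probability which is uniform on each $J_t$. It gives
$J_t$ the mass $2^{s-t}$ if $s<t$, and the mass zero otherwise. So $k$ is constant
on $J_t$, and its sum over $J_t$ equals
\[
 c_t(\alpha):=-\frac{\alpha_t}2+\sum_{s<t}2^{s-t-1}\alpha_s\in[-1,1].
\]
The set $\{\omega<\vare\}$ is the union of the $J_t$ with $\vare_t=1$, and these
sets follow each other in the order of increasing $t$.

Let $\alpha'$ be a second sequence of signs, with coefficients $k'$. Put
\[
 l_t:=c_t(\alpha)\one_{\{\vare_t=1\}},\qquad
 l'_t:=c_t(\alpha')\one_{\{\vare_t=1\}} .
\]
Since $k'$ has sum zero, we have
$\langle x_\omega,T_{\alpha'}g(\vare)\rangle=-\sum_{\tau<\omega}k'(\tau)$. If
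$\omega\in J_t$ and $\vare_t=1$, this differs from $-\sum_{u<t}l'_u$ by at most
one. Consequently
\begin{equation}\label{eq:area}
 Z:=\big\langle P_\vare T_\alpha f(\vare),T_{\alpha'}g(\vare)\big\rangle
 =-\sum_{u<t}l_tl'_u+R,\qquad|R|\le M .
\end{equation}

Now let $\vare$ be uniformly distributed and independent of the pair
$(\eta,\eta')$ of Lemma \ref{le:coupling}. We choose
\[
 \alpha_s:=\eta_s\vare_s,\qquad\alpha'_s:=\eta'_s\vare_s .
\]
Since $\eta$ is uniform, $\alpha$ is independent of $\vare$. The same is true for
$\alpha'$. Each fixed transform has norm at most $2\umd_2(E)$ on $L^2_E$, and by
self-adjointness also on $L^2_{E^*}$. Therefore
\begin{equation}\label{eq:Zupper}
 |\E Z|\le C_0\big(\E\|T_\alpha f(\vare)\|^2\big)^{1/2}
 \big(\E\|T_{\alpha'}g(\vare)\|^2\big)^{1/2}\le4C_0^2\,\umd_2(E)^2 .
\end{equation}

For a lower bound we fix $\eta,\eta'$ and integrate in $\vare$. For $0\le u<t$,
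\[
 \E_ul_t=-\frac{\eta_t}4+\frac12\sum_{s\le u}2^{s-t-1}\eta_s\vare_s ,
\]
and the last term has modulus at most $2^{u-t-1}$. In the same way
$\E_0l'_u=-\eta'_u/4$. As $l'_u$ depends only on $\vare_1,\dots,\vare_u$ and is
bounded by one, it follows that
\[
 \Big|\E_0(l_tl'_u)-\frac{\eta_t\eta'_u}{16}\Big|\le2^{u-t-1}
 \qquad(1\le u<t\le M).
\]
These errors add up to at most $M$. By \eqref{eq:area} and Lemma
\ref{le:coupling},
\[
 -\E Z\ge\frac1{16}\sum_{u<t}\E\,\eta_t\eta'_u-2M\ge\frac{M\log M}{8\pi^2}-3M .
\]
Together with \eqref{eq:Zupper} this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:kadets}]
Let $X$ be non-superreflexive. Lemma \ref{le:james} and Theorem \ref{th:lower} with
$M=\lfloor\log_2n\rfloor$ give Theorem \ref{th:main}(i) for large $n$. For the
remaining $n$ we use $u_n(X)\ge1$. The statements about $\J$ follow from Lemma
\ref{le:J}(i) and Theorem \ref{th:upper}.
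\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mult}]
By \cite[Theorems 3.1 and 4.1]{GMS}, the norm of $T_m$ on $L^p_E(\R^d)$ is
equivalent to $\umd_p(E)$ in the even case, and to the norm of $\htt$ on
$L^p_E(\R)$ in the odd case, with constants independent of $E$. Both quantities are
equivalent to their values at $p=2$, by \eqref{eq:extra} and by
Calder\'on--Zygmund theory respectively. So the even case is Theorem
\ref{th:main}. For the odd case let $X$ be non-superreflexive. By Lemma
\ref{le:james}, $\sigma_n$ factors with constant $C_0$ through an $n$-dimensional
subspace of $X$. Hence $h_n(X)\ge c(X)\log n$ by \eqref{eq:defant}. On the other
hand, $h_n(\J)\le d_n(\J)\le C\log n$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Additional remarks}\label{se:remarks}

One may measure the growth by the length of the martingale instead of the
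dimension. Let $\mu_M(X)$ be the best constant in the $L^2$-version of the UMD
inequality for Walsh--Paley martingales with $M$ steps. The values of such a
martingale span at most $2^M$ dimensions, and the proof of Theorem \ref{th:lower}
uses only $M$ steps. So for $M\ge2$ we have
\[
 \mu_M(X)\ge c(X)\sqrt{M\log M}\quad\text{if $X$ is not superreflexive},
 \qquad\mu_M(\J)\sim\sqrt{M\log M}.
\]
In particular, $\mu_M(X)=o(\sqrt{M\log M})$ implies superreflexivity, while the
weaker condition $\mu_M(X)=o(M)$ does not even imply reflexivity.

The factor $\sqrt{\log\log n}$ cannot be detected from the operators $\sigma_N$
alone. Indeed, Lorist and van Neerven \cite{LvN} construct $N$-dimensional spaces
through which $\sigma_N$ factors with constant one and whose UMD-constant is of
order $\sqrt{\log N}$. What a non-superreflexive space provides in addition is the
bound on the basis projections in \eqref{eq:james}. Theorem \ref{th:lower} shows
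that in the spaces of \cite{LvN} no factorization of $\sigma_N$ with bounded
constants can have uniformly bounded basis projections.

James \cite{James2} found a non-reflexive space of type $2$. We do not know whether
a non-reflexive space of type $2$ can satisfy $d_n(X)=O(\log n)$. Nor have we
determined the infimum of $\liminf_nd_n(X)/\log n$ over all non-superreflexive
spaces; Theorem \ref{th:kadets} shows that it is finite.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
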